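\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Condition}[Theorem]{Condition}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\vep}{\varepsilon}
\newcommand{\CM}{\mathrm{CM}_n(\boldsymbol{d})}
\newcommand{\convp}{\stackrel{\mathbb P}{\longrightarrow}}
\newcommand{\convd}{\stackrel{d}{\longrightarrow}}
\newcommand{\op}{o_{\mathbb P}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\miss}{\mathrm{miss}}
\newcommand{\indic}[1]{\mathbf{1}_{\{#1\}}}

\title{First passage percolation under congestion:\\ the routing capacity of sparse random graphs}
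\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study first passage percolation on the configuration model when many pairs of vertices must be connected at once and no edge may be used twice. The degrees have finite variance, and the edge weights are i.i.d., positive and integrable. We determine, to first order, the largest number of random pairs that can be joined by edge-disjoint paths within a given total weight.

This number is of order $n/\log n$. The constant is the entropy of a dimer model, which we compute from a cavity equation. Without a weight constraint, the random $d$-regular graph can link $(c_d+o(1))n/\log n$ random pairs and no more, where $c_3=\frac12\log 2$ and $c_d=\log((d-1)!!)$ for even $d$. In light traffic, the weight per path reduces to the single-path value $\alpha^{-1}\log n$, with $\alpha$ the Malthusian parameter. The proof turns any exponentially large family of trail systems into a routing, using $o(n)$ random links hidden inside the graph.

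The results carry over to uniform graphs with given degrees, Erd\H{o}s--R\'enyi graphs and rank-1 inhomogeneous random graphs.
\end{abstract}

\noindent{\bf MSC2020 subject classification:} 60C05, 05C80, 90B15, 82B20.

\section{Introduction and results}

\subsection{Motivation}

First passage percolation describes a network that carries a single message. Every edge receives a random weight, and one looks for the lightest path between two vertices. On sparse random graphs this problem is well understood. Bhamidi, van der Hofstad and Hooghiemstra \cite{BHH} showed that, in the configuration model with finite-variance degrees, the minimal weight between two typical vertices is $\log n$ divided by a Malthusian parameter, plus a term that converges in distribution. They also proved a central limit theorem for the number of edges on the optimal path. Later work has treated more general weights \cite{DSS}, other underlying graphs \cite{DK} and strong disorder \cite{AS,BS}. In all of these problems, different routes do not interact.

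The communication and transport networks that motivate \cite{BHH} carry many messages at the same time, and the random weights serve there as a substitute for congestion. One would like to treat congestion itself. How many connections can a network sustain when they compete for edges, and at what cost? Questions of this kind on flows through random networks are studied in \cite{Ald,AB}. Their basic combinatorial form is the \emph{edge-disjoint paths problem}: join given pairs of vertices by paths that share no edge.

A typical connection needs of order $\log n$ edges, so a sparse graph can serve at most of order $n/\log n$ random pairs. A long line of work, starting with \cite{PU}, shows that this order is attained on random graphs \cite{BFSU,FZ} and on strong expanders \cite{Fri,AC,DKN}. These papers give efficient algorithms and allow worst-case pairs. However, they lose a constant factor, and mostly require large degrees. The optimization problem has also been studied numerically by message passing \cite{DFSY,Alt}. To our knowledge, the constant has not been determined for any sparse random graph, including the random cubic graph.

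In this paper we find the constant, and the whole trade-off between the number of connections and their total weight, for the random graphs of \cite{BHH}. The answer follows a simple principle. Directing a path to a prescribed endpoint uses up $\log n$ units of entropy. The graph has a linear amount of entropy available, namely the logarithm of the number of ways to pack long trails into it. \emph{All of this entropy can be spent on routing.}

\paragraph{Organization of this section.}
Section \ref{sec-model} contains the model and the main result. The limit is identified in Section \ref{sec-cavity}. Other random graphs are treated in Section \ref{sec-related} and examples in Section \ref{sec-examples}. Section \ref{sec-disc} discusses the method and what remains open.

We write $[n]=\{1,\ldots,n\}$ and $(n)_j=n(n-1)\cdots(n-j+1)$, and abbreviate ``with probability tending to one'' to whp. Logarithms are natural. The letters $C$ and $a$ denote positive constants that may change from line to line.

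\subsection{Configuration model and main result}\label{sec-model}

\paragraph{Configuration model.}
Give vertex $v\in[n]$ a number $d_v\ge0$ of half-edges, where $\ell_n=\sum_v d_v$ is even. Pairing the half-edges uniformly at random produces the multigraph $\CM$. Let $D_n$ be the degree of a uniform vertex.

\begin{Condition}[Regularity of the degrees]\label{cond}
There is a random variable $D$ such that $D_n\convd D$, $\expec[D_n^2]\to\expec[D^2]<\infty$ and $\nu=\expec[D(D-1)]/\expec[D]>1$.
\end{Condition}

Put $\mu=\expec[D]$, and let $D^\star$ be the size-biased version of $D$. Consider the branching process whose root has $D$ children and whose other individuals have $D^\star-1$ children. Its survival probability $\zeta>0$ is the asymptotic proportion of vertices in the giant component. If $D\ge3$ a.s., then $\zeta=1$.

\paragraph{Weights and demands.}
The edges carry i.i.d.\ weights $X_e$, distributed as a random variable $X$ with $\prob(X>0)=1$ and $\expec[X]<\infty$. Constant weights are allowed. Independently, we draw $k=k_n$ \emph{demands} $(U_r,V_r)$, $r\in[k]$, whose $2k$ \emph{terminals} are i.i.d.\ uniform vertices. For $x\in(0,\infty]$, let $R_n(x)$ be the largest number of demands whose terminals can be joined by pairwise edge-disjoint paths of total weight at most $xn$.

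\begin{Theorem}[Routing capacity]\label{thm-main}
Assume Condition \ref{cond}. There is a concave non-decreasing function $s\colon(0,\infty]\to(0,\infty)$, depending only on the laws of $D$ and $X$, with the following property. If $k\le n$ and $k\log n/n\to c\in(0,\infty]$, then for every $x\in(0,\infty]$,
\begin{equation}\label{main}
\frac{\log n}{n}\,R_n(x)\convp\min\{\zeta^2c,\ s(x)\}.
\end{equation}
\end{Theorem}

We call $c^\star=s(\infty)$ the \emph{routing capacity}. About $\zeta^2k$ demands have both terminals in the same component. When $\zeta^2c<c^\star$, all but $o(k)$ of these can be served simultaneously, and the least total weight needed is $(\Psi(\zeta^2c)+o(1))n$, where
\[
\Psi(y)=\inf\{x\colon s(x)\ge y\}.
\]
When $\zeta^2c>c^\star$, the network saturates at $(c^\star+o(1))n/\log n$ connections.

\subsection{Trail systems and the cavity equation}\label{sec-cavity}

A \emph{trail system} $S$ consists of a set of \emph{used} edges together with, at every vertex, a partial matching of the half-edges of used edges. An unmatched half-edge of a used edge is an \emph{end}. Following the matchings splits the used edges into open and closed trails. Let $X(S)$ be the total weight of the used edges and $\partial(S)$ the number of ends. We call $S$ \emph{almost closed} if $\partial(S)\le n/\log n$. Let $N_n(x)$ be the number of almost closed systems in $\CM$ with $X(S)\le xn$.

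For $h\in(0,1]$, let $\phi$ be normal with mean $h$ and variance $1$. Then $\expec[\phi^j]$ counts the partial matchings of $j$ points, with a factor $h$ for each unmatched point. For $\bx=(x_1,\ldots,x_m)\in(0,\infty)^m$ and $m\ge0$, define
\[
P_h(\bx)=\expec\Big[\prod_{j=1}^m(1+\phi x_j)\Big],\qquad
F_h(\bx)=\frac{1}{P_h(\bx)}\,\expec\Big[\phi\prod_{j=1}^m(1+\phi x_j)\Big].
\]
Fix $\beta\ge0$. Put $w=\e^{-\beta X}$, and consider the \emph{cavity equation}
\begin{equation}\label{rde}
Y\stackrel{d}{=}F_h(w_1Y_1,\ldots,w_{D^\star-1}Y_{D^\star-1}).
\end{equation}
Here and below, indexed or primed variables are copies of the original ones, and all variables are independent. Given a solution $Y$, set
\begin{equation}\label{bethe}
\Phi(\beta,h)=\expec\big[\log P_h(w_1Y_1,\ldots,w_DY_D)\big]-\frac{\mu}{2}\,\expec\big[\log(1+wYY')\big].
\end{equation}

\begin{Theorem}[Identification of the limit]\label{thm-id}
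Equation \eqref{rde} has a unique solution on $(0,\infty)$, and the limit $\Phi(\beta)=\lim_{h\downarrow0}\Phi(\beta,h)$ exists. The function in Theorem \ref{thm-main} is
\begin{equation}\label{s-def}
s(x)=\inf_{\beta\ge0}\,\{\Phi(\beta)+\beta x\}\quad(0<x<\infty),\qquad c^\star=s(\infty)=\Phi(0).
\end{equation}
Moreover, $n^{-1}\log N_n(x)\convp s(x)$.
\end{Theorem}

The single-path constant of \cite{BHH} appears as the slope of $s$ at the origin.

\begin{Theorem}[Light traffic]\label{thm-light}
Let $\alpha$ solve $\nu\,\expec[\e^{-\alpha X}]=1$. Then $\Phi(\beta)>0$ for $\beta<\alpha$ and $\Phi(\beta)=0$ for $\beta>\alpha$. Consequently, $s(x)/x\to\alpha$ as $x\downarrow0$.
\end{Theorem}

Thus, when $yn/\log n$ pairs are served, the optimal weight per path is asymptotic to $(\Psi(y)/y)\log n$, and $\Psi(y)/y$ decreases to $1/\alpha$ as $y\downarrow0$.

\subsection{Related random graph models}\label{sec-related}

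\begin{Theorem}[Extension to simple random graphs]\label{thm-ext}
Theorems \ref{thm-main} and \ref{thm-id} hold for the uniform simple graph with degrees satisfying Condition \ref{cond}. They also hold for every random simple graph that is uniform given its degrees, provided that these degrees satisfy Condition \ref{cond} in probability.
\end{Theorem}

This covers random $d$-regular graphs with $d\ge3$, and the Erd\H{o}s--R\'enyi graph with mean degree $\lambda>1$, for which $D$ is Poisson. It also covers supercritical generalized random graphs whose vertex weights converge in distribution and in second moment \cite[Chapters 6 and 7]{vdH1}.

\subsection{Examples}\label{sec-examples}

\paragraph{Random regular graphs.}
Let $D=d\ge3$ and $X=1$, so that the weight of a path is its hopcount. In Section \ref{sec-ext} we show that, with $N$ standard normal,
\begin{equation}\label{regular}
\Phi(\beta)=\log\max_{0\le\theta\le\pi/2}\expec\big[(\cos\theta+\e^{-\beta/2}N\sin\theta)^d\big].
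\end{equation}
The capacity does not depend on the weights. It equals
\begin{equation}\label{values}
c^\star=\tfrac12\log2\quad\text{for }d=3,\qquad c^\star=\log\big((d-1)!!\big)\quad\text{for even }d.
\end{equation}
Dividing the number of edges by the typical distance $\log_{d-1}n$ gives the natural upper bound $c^\star\le\frac d2\log(d-1)$. By \eqref{values}, the true capacity is exactly one third of this bound for $d=3$, and one half for $d=4$.

\paragraph{The cubic graph.}
For $d=3$ and $w=\e^{-\beta}\in[\frac12,1]$, formula \eqref{regular} gives $\Phi(\beta)=\log\big(2w^{3/2}/\sqrt{3w-1}\big)$. Hence $\Phi'(0)=-3/4$ and $\Psi(c^\star)=3/4$. At capacity, an optimal routing therefore uses only half of the edges. Its paths have average length $\frac32\log_2n$, which is one and a half times the typical distance.

\subsection{Discussion}\label{sec-disc}

\noindent(a) {\bf Universality.} The constant $\alpha$ sees the degrees only through $\nu$. The function $s$ involves the whole degree law, but it is the same in all models of Theorem \ref{thm-ext}. No density for the weights, and no logarithmic moment as in \cite{BHH}, is needed.

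\smallskip\noindent(b) {\bf Sources of the method.} The upper bound is a counting argument that goes back to Shannon's bound for telephone exchanges \cite{Sha}. Entropies of long cycles in random graphs appear in \cite{MM}. We pass to dimers by a decoration in the manner of Fisher \cite{Fis}, and then use the recursion of Heilmann and Lieb \cite{HL}, as in \cite{BGKNT,BLS}. Lemma \ref{lem-plant} is a variant of the planting proof \cite{MNSZ} of the spread lemma \cite{ALWZ,FKNP}. The pigeonholing in Lemma \ref{lem-tree} is familiar from \cite{Bou}. The main new step is the conversion of entropy into a routing, in Propositions \ref{prop-blocks}--\ref{prop-hidden}.

\smallskip\noindent(c) {\bf Serving every demand.} With i.i.d.\ terminals, $o(k)$ exceptions cannot be avoided, because some vertices are terminals of more demands than they have edges. We do not prove that \emph{all} demands can be served below capacity when the terminals are distinct. Nor do we treat worst-case demands.

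\smallskip\noindent(d) {\bf Algorithms and fluctuations.} Our proof shows existence only. It is open whether a polynomial-time algorithm reaches $c^\star$. The second-order term in \eqref{main} is also open.

\smallskip\noindent(e) {\bf Other constraints.} We expect the same principle for vertex-disjoint paths, for edges of larger capacity, and for degrees with infinite variance.

\section{Proof: from trail systems to routings}

\subsection{Preliminaries}

We use three standard consequences of Condition \ref{cond}. Below, $\omega(\delta)$ denotes a quantity that tends to $0$ as $\delta\downarrow0$, uniformly in large $n$.

\smallskip\noindent{\bf (P1) Small sets.} The \emph{local state} of a system at $v$ records which half-edges of $v$ are used and how they are matched. There are at most $(d_v+1)^{d_v}$ local states. Since $\sum_vd_v^2=O(n)$, there are at most $\e^{C_0n}$ systems, for some constant $C_0$. For the same reason, any $\delta n$ vertices have total degree at most $\omega(\delta)n$, and there are at most $\e^{\omega(\delta)n}$ ways to choose at most $\delta n$ vertices and a local state at each. Over any $\delta n$ edges $uv$, the sum of $\log(2d_ud_v)$ is at most $\omega(\delta)n$. Since $\expec[X]<\infty$, whp any $\delta n$ edges have total weight at most $\omega(\delta)n$.

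\smallskip\noindent{\bf (P2) Exploration.} We may build $\CM$ by repeatedly selecting an unpaired half-edge and pairing it with a uniform unpaired partner. Call a vertex \emph{fresh} if this process has not yet touched it. In an \emph{exploration} from a fresh root, the half-edges of the root start out active, and each step pairs an active half-edge. If the partner belongs to a fresh vertex, the other half-edges of that vertex become active.

While only $o(n)$ vertices have been touched, each increment of the number of active half-edges is at least $-2$, and its conditional law is within $o(1)$ of that of $D^\star-2$ in total variation. So, for fixed $\Delta$ and $\vep>0$ and large $n$, the increments dominate i.i.d.\ variables that equal $-2$ with probability $\vep$, and $\min\{D^\star,\Delta\}-2$ otherwise. For large $\Delta$ and small $\vep$, the resulting random walk has positive drift. Started from $D$, it stays positive with probability arbitrarily close to $\zeta$.

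\smallskip\noindent{\bf (P3) Local convergence.} The graph $\CM$ converges locally in probability to the branching process of Section \ref{sec-model} \cite[Chapter 4]{vdH2}. The same then holds with i.i.d.\ weights on the edges.

\subsection{Overview of the proof}

We reduce the theorems to five propositions. The first two concern counting. Let
\[
Z_n(\beta,h)=\sum_S\e^{-\beta X(S)}h^{\partial(S)},
\]
where the sum is over all trail systems of $\CM$. Let $\langle\cdot\rangle_{\beta,h}$ denote expectation under the associated Gibbs measure on systems.

\begin{Proposition}[Free energy]\label{prop-free}
Let $\beta\ge0$ and $h\in(0,1]$. Equation \eqref{rde} has a unique solution on $(0,\infty)$, and
\[
\frac1n\log Z_n(\beta,h)\convp\Phi(\beta,h),\qquad
\frac1n\langle X(S)\rangle_{\beta,h}\convp u(\beta,h):=\frac\mu2\,\expec\Big[X\frac{wYY'}{1+wYY'}\Big].
\]
The function $\Phi(\cdot,h)$ is continuously differentiable on $[0,\infty)$, with derivative $-u(\cdot,h)$.
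\end{Proposition}

It follows that $\Phi(\beta,h)\in[0,C_0]$ is non-decreasing in $h$, and convex and non-increasing in $\beta$. So $\Phi(\beta)$ exists, and from now on we \emph{define} $s$ by \eqref{s-def}. This function is concave and non-decreasing, and hence continuous on $(0,\infty)$. Since $u\le\mu\expec[X]/2$, we have $s(x)=\Phi(0)$ for $x\ge\mu\expec[X]/2$. For $x>\mu\expec[X]/2$, the weight constraint is whp void. It is therefore enough to treat $x<\infty$.

\begin{Proposition}[Entropy of almost closed systems]\label{prop-entropy}
For $x\in(0,\infty)$, we have $n^{-1}\log N_n(x)\convp s(x)$.
\end{Proposition}

The next proposition cuts a large family of systems into blocks that behave like the stages of a switching network. Say that a random permutation $g$ of $[m]$ is \emph{$(k,L)$-dispersed} if there are disjoint sets $I_1,\ldots,I_L\subset[m]$ of size $k$, and numbers $\lambda_1,\ldots,\lambda_L\ge0$, such that
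\begin{equation}\label{dispersed}
\sum_{t=1}^L\lambda_t\ge\log k,\qquad
\prob\big(g(i)=j\mid g(1),\ldots,g(i-1)\big)\le\e^{-\lambda_t}\quad\text{for all }t\in[L],\ i\in I_t,\ j\in[m].
\end{equation}
Throughout the paper,
\[
M=\lceil(\log n)^{0.9}\rceil,\qquad M'=\lceil(\log n)^{0.8}\rceil,\qquad K=\lceil(\log n)^{0.5}\rceil,\qquad \ell=\lceil n/(\log n)^{0.25}\rceil.
\]

\begin{Proposition}[Cutting into blocks]\label{prop-blocks}
Let $0<c_1<s_1$ and $k_1=\lfloor c_1n/\log n\rfloor$. Whp the following holds for every family $\mathcal S$ of at least $\e^{s_1n}$ almost closed systems in $\CM$. There are pairwise edge-disjoint directed paths $\In_1,\ldots,\In_m,\Out_1,\ldots,\Out_m$ with $M'$ edges each, and a random permutation $g$ of $[m]$, such that:
\begin{enumerate}
\item[(a)] for every possible value of $g$, some $S\in\mathcal S$ contains edge-disjoint paths $B_1,\ldots,B_m$, where $B_i$ begins with $\In_i$ and ends with $\Out_{g(i)}$;
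\item[(b)] $g$ is $(k_1,L)$-dispersed for some $L=O((\log n)^{0.1})$.
\end{enumerate}
\end{Proposition}

We next wire the stages together. Take $k$ \emph{sources} $\mathsf u_r$, $k$ \emph{destinations} $\mathsf v_r$, a set $[m]$ of \emph{entries} and a separate set $[m]$ of \emph{exits}. A \emph{link} is a pair of the form (source, entry), (exit, entry) or (exit, destination). Let $g$ be $(k,L)$-dispersed, viewed as a map from entries to exits. For bijections $\tau_t\colon[k]\to I_t$, $t\in[L]$, define the \emph{wiring}
\begin{equation}\label{wiring}
A(g,\tau)=\bigcup_{r\in[k]}\Big\{(\mathsf u_r,\tau_1(r)),\ (g\tau_1(r),\tau_2(r)),\ \ldots,\ (g\tau_{L-1}(r),\tau_L(r)),\ (g\tau_L(r),\mathsf v_r)\Big\}.
\end{equation}
It leads each source to its own destination through $L$ blocks.

\begin{Proposition}[Random links suffice]\label{prop-links}
Let $\mathcal W$ contain each link independently with probability $p\ge8\e^3/k$. Then
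\[
\expec\Big[\min_{g,\tau}|A(g,\tau)\setminus\mathcal W|\Big]\le\frac{\e^2(L+2)}{p},
\]
where the minimum is over all $\tau$ and all possible values of $g$.
\end{Proposition}

Finally, the configuration model already contains the random links that we need.

\begin{Proposition}[Hidden links]\label{prop-hidden}
Let $0<c_1<\zeta^2c_0<\infty$, $k=\lfloor c_0n/\log n\rfloor$ and $k_1=\lfloor c_1n/\log n\rfloor$. The weighted graph $G=\CM$ and the demands can be coupled with a weighted multigraph $G'$ on $[n]$ such that:
\begin{enumerate}
\item[(a)] Given its degrees $d_v'$, the graph $G'$ is a configuration model with i.i.d.\ weights distributed as $X$. Further, $d'_v\le d_v$ for all $v$, with equality for all but $o(n)$ vertices.
\item[(b)] Each edge $e$ of $G'$ corresponds to a trail $T_e$ in $G$ with the same endpoints, and these trails are edge-disjoint. One edge of $T_e$ has the weight of $e$. All other edges of $G$ together have weight $\op(n)$.
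\item[(c)] Whp $G$ contains $\ell$ oriented \emph{connecting edges} and, for each terminal of $k_1$ of the demands, a connected \emph{access graph} containing that terminal and $K$ marked vertices. These subgraphs are edge-disjoint from one another and from the trails.
\item[(d)] Each marked vertex, and each endpoint of a connecting edge, lies on the trail $T_e$ of a specified edge $e$ of $G'$, called its \emph{location}. Given the event in (c) and the weighted graph $G'$, the locations are independent uniform edges of $G'$.
\end{enumerate}
\end{Proposition}

\subsection{Completion of the proof of Theorems \ref{thm-main} and \ref{thm-id}}

Positivity of $s$ is proved together with Theorem \ref{thm-light} in Section \ref{sec-light}. Given the propositions, it remains to prove \eqref{main}.

\paragraph{Upper bound.}
By (P3), a proportion $1-\zeta-\vep$ of the vertices whp lie in components of size at most $C(\vep)$. A demand with a terminal in such a component is connected with probability $O(1/n)$. Hence $R_n(x)\le(\zeta^2+\op(1))k$.

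Next let $t>s(x)$ and $j=\lceil tn/\log n\rceil$. Choose $\beta$ and $h$ with $\Phi(\beta,h)+\beta x<t$. Whp fewer than $\log n$ demands have $U_r=V_r$. If also $R_n(x)\ge j+\log n$, then some system $S$ with $X(S)\le xn$ consists of $j$ open trails that join the terminals of $j$ distinct demands. For a fixed $S$, the probability of this over the demands is at most $(2k/n^2)^j\le(2/n)^j$. Given the weighted graph, the probability that such an $S$ exists is therefore at most
\[
(2/n)^j\,h^{-2j}\,\e^{\beta xn}Z_n(\beta,h)=\exp\big\{n\big(\Phi(\beta,h)+\beta x-t+\op(1)\big)\big\}\convp0 .
\]

\paragraph{Lower bound.}
Let $0<c_1<\min\{\zeta^2c,s(x)\}$. By discarding demands, we may assume that $k=\lfloor c_0n/\log n\rfloor$ with $\zeta^2c_0>c_1$. Choose $x'<x$ and $s_1$ with $c_1<s_1<s(x')$, and use the coupling of Proposition \ref{prop-hidden}.

Every sequence of realizations of the degrees of $G'$ satisfies Condition \ref{cond} with the same $D$. So Propositions \ref{prop-entropy} and \ref{prop-blocks} apply to $G'$. Whp the family $\mathcal S$ of almost closed systems of $G'$ with weight at most $x'n$ has at least $\e^{s_1n}$ members. We obtain paths $\In_i,\Out_j$ and a $(k_1,L)$-dispersed permutation $g$. These paths, and the law of $g$, depend only on the weighted graph $G'$.

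Keep a Poisson$(\ell/2)$ number of the connecting edges, and an independent Poisson$(K/2)$ number of the marked vertices of each access graph. Where a Poisson variable exceeds the supply, add fictitious uniform locations. Whp no fictitious connecting edge is needed. Only $\op(k_1)$ demands need fictitious marked vertices, and we give these demands up at the end.

Relabel the $k_1$ demands of Proposition \ref{prop-hidden}(c) by $[k_1]$, and declare links present as follows.
\begin{itemize}
\item The link $(j,i)$ is present if a kept connecting edge leads from a location in $\Out_j$ to a location in $\In_i$.
\item The link $(\mathsf u_r,i)$ is present if the access graph of $U_r$ has a kept marked vertex located in $\In_i$.
\item The link $(j,\mathsf v_r)$ is present if the access graph of $V_r$ has a kept marked vertex located in $\Out_j$.
\end{itemize}
The paths $\In_i,\Out_j$ are edge-disjoint, so the numbers of witnesses of different links are independent Poisson variables. As $G'$ has $O(n)$ edges, their means are at least
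\[
a\min\{\ell M'^2/n^2,\ KM'/n\}\ge a(\log n)^{1.3}/n.
\]
The present links thus contain a random set $\mathcal W$ as in Proposition \ref{prop-links}, with $p=(\log n)^{1.2}/n$. We have $k_1p\to\infty$ and $(L+2)/p=O(n/(\log n)^{1.1})$. By Proposition \ref{prop-links} and Markov's inequality, some wiring $A(g,\tau)$ has only $\op(k_1)$ absent links.

Take $S$ and $B_1,\ldots,B_m$ for this value of $g$. Consider a demand $r$ whose $L+1$ links in \eqref{wiring} are all present. Walk from $U_r$ through its access graph to the marked vertex located in $\In_{\tau_1(r)}$. Follow the trails $T_e$, $e\in B_{\tau_1(r)}$, up to the required connecting edge, and cross it. Continue along $B_{\tau_2(r)}$, and so on, and finish through the access graph of $V_r$. This walk contains a path from $U_r$ to $V_r$.

Different demands use different blocks, connecting edges and access graphs, so these paths are edge-disjoint. Their total weight is at most $X(S)+\op(n)$, which is whp less than $xn$. Hence $R_n(x)\ge(1-\op(1))k_1$. \qed

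\section{The cavity equation: proof of Proposition \ref{prop-free} and Theorem \ref{thm-light}}

Write $\bx^{-j}$ for $\bx$ with its $j$th coordinate removed. The definitions and Gaussian integration by parts give
\begin{equation}\label{identities}
P_h(\bx)=P_h(\bx^{-j})\big(1+x_jF_h(\bx^{-j})\big),\qquad
F_h(\bx)=h+\sum_{j=1}^m\frac{x_j}{1+x_jF_h(\bx^{-j})}.
\end{equation}
In particular,
\begin{equation}\label{F-bounds}
h\le F_h(\bx)\le h+\min\Big\{\frac mh,\ \sum_jx_j\Big\}.
\end{equation}

\subsection{Dimers and decay of correlations}

Put $w_e=\e^{-\beta X_e}$. A \emph{network} is a weighted multigraph in which some edges have been cut in two, and each resulting half-edge $i$ carries a field $x_i>0$. A trail system may use a cut half-edge regardless of its former partner, and then receives the factor $x_i$.

Form an auxiliary graph whose nodes are the half-edges. Join any two half-edges at the same vertex with activity $1$. Join the two halves of an uncut edge $e$ with activity $1/w_e$. Give each node $i$ the monomer weight $h_i=h$ if it is uncut, and $h_i=h+1/x_i$ if it is cut. For a set $B$ of nodes, let $\mathsf M(B)$ be the sum, over all matchings of $B$, of the product of the activities of the matched pairs and the monomer weights of the unmatched nodes.

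A pair matched across an edge represents an unused edge, and the term $1/x_i$ represents an unused cut half-edge. So the partition function of the network equals $\mathsf M(\text{all nodes})\prod_ew_e\prod_ix_i$. Splitting according to the status of $i$, the ratios $\rho(i,B)=\mathsf M(B)/\mathsf M(B\setminus\{i\})$ satisfy
\begin{equation}\label{HL}
\rho(i,B)=h_i+\sum_{j\in B\setminus\{i\}}\frac{\text{activity of }ij}{\rho(j,B\setminus\{i\})}.
\end{equation}
Call a node \emph{free} if it has monomer weight $h$ and is joined only to nodes at its own vertex. By \eqref{HL}, a free node at $v$ has $\rho\in[h,h+d_v/h]$.

Choose $\Delta$ so large that $\nu_\Delta=\expec[(D^\star-1)\indic{D^\star>\Delta}]$ satisfies $4\nu\nu_\Delta<1$. Call a vertex \emph{light} if its degree is at most $\Delta$, and put
\[
\vep_r=\Big(\frac{\Delta}{\Delta+h^2}\Big)^{r/2-1}\log\Big(1+\frac{\Delta}{h^2}\Big).
\]

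\begin{Lemma}[Decay of correlations]\label{lem-decay}
Let $i$ be a free node at $v$. Suppose that two networks, with their node sets $B$, coincide on the ball of radius $r$ around $v$. Suppose also that this ball is a tree, in which every path of $r$ steps from $v$ has at least $r/2$ light vertices before its last one. Then the two values of $\log\rho(i,B)$ differ by at most $\vep_r$.
\end{Lemma}

\begin{proof}
For a vertex $u$ of the ball, consider its half-edge towards $v$, with the partner removed; for $u=v$, consider $i$. Let $\vep(u)$ be the largest discrepancy of $\log\rho$ at this free node, over all pairs of node sets that coincide on the ball. We always have $\vep(u)\le\log(1+d_u/h^2)$.

Let $u$ be at distance less than $r$ from $v$. By \eqref{HL}, its ratio is $h+\Sigma$ with $\Sigma\le d_u/h$. Keep applying \eqref{HL} to the nodes at $u$. This expresses $\Sigma$ through sums, reciprocals and positive constants in terms of ratios of free nodes at children of $u$. None of these operations increases a discrepancy of logarithms. The map $\log\Sigma\mapsto\log(h+\Sigma)$ has derivative at most $d_u/(d_u+h^2)$. Hence
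\[
\vep(u)\le\frac{d_u}{d_u+h^2}\,\max_{u'\text{ child of }u}\vep(u').
\]
Starting at $v$, follow maximizing children up to the $\lceil r/2\rceil$th light vertex. If the children run out earlier, the discrepancy is zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop-free}}

On a finite tree with fields at its boundary, the ratio of the free node at a vertex is $F_h$ evaluated at one number for each other half-edge there. This number is the field if the half-edge is cut, and $w_e$ times the ratio at the child otherwise.

Consider the branching process with offspring $D^\star-1$. The expected number of paths of $r$ steps from the root that violate the condition in Lemma \ref{lem-decay} is at most $2^r(\nu\nu_\Delta)^{r/2}$. So the condition holds a.s.\ for all large $r$. The recursion from depth $r$ therefore converges a.s.\ as $r\to\infty$, uniformly in $\beta$ and in the boundary values. Its limit $Y$ is the unique solution of \eqref{rde}, and it is continuous in $\beta$. In particular, $u(\cdot,h)$ is continuous.

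Now consider $\CM$. For a half-edge $j$, let $j'$ be its partner and $e(j)$ its edge. By \eqref{F-bounds} and Brouwer's theorem, there are numbers $y_i\in[h,h+d_v/h]$, one for each half-edge $i$ at each vertex $v$, such that
\[
y_i=F_h\big((x_j)_{j\text{ at }v,\ j\ne i}\big),\qquad\text{where }x_j=w_{e(j)}y_{j'}.
\]
Cut the edges one at a time, giving each half-edge $j$ the field $x_j$. At the end, the partition function is $\prod_vP_h((x_j)_{j\text{ at }v})$.

Consider the step at which $e=\{i,i'\}$ is cut. For $\sigma,\sigma'\in\{0,1\}$, let $Z_{\sigma\sigma'}$ be the partition function of the current network, with no factor for $e$, in which $i$ is used if and only if $\sigma=1$, and $i'$ if and only if $\sigma'=1$. The cut changes the partition function from
\[
Z_{00}+w_eZ_{11}\qquad\text{to}\qquad Z_{00}+x_iZ_{10}+x_{i'}Z_{01}+x_ix_{i'}Z_{11}.
\]
The quotients $Z_{10}/Z_{00}$, $Z_{11}/Z_{01}$ and $Z_{01}/Z_{00}$ are ratios $\rho$ of the free nodes $i$, $i$ and $i'$.

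Call $e$ \emph{good} if its $(r+1)$-neighborhood in $\CM$ is a tree and the path condition of Lemma \ref{lem-decay} holds on both sides of $e$. For good $e$, compare with the network in which the edges leaving the two balls of radius $r$ are cut as well. There the three quotients are exactly $y_i$, $y_i$ and $y_{i'}$, by induction from the boundary. By Lemma \ref{lem-decay}, cutting $e$ therefore increases the logarithm of the partition function by $\log(1+w_ey_iy_{i'})+O(\vep_r)$. For any edge $uv$, the change is at most $C\log(2d_ud_v)$ in absolute value, where $C$ depends on $h$.

By (P3), the proportion of edges that are not good vanishes as $n\to\infty$ and then $r\to\infty$. With (P1), this gives
\begin{equation}\label{finite-bethe}
\log Z_n(\beta,h)=\sum_v\log P_h\big((x_j)_{j\text{ at }v}\big)-\sum_{e=\{i,i'\}}\log(1+w_ey_iy_{i'})+\op(n).
\end{equation}
For good $e$, Lemma \ref{lem-decay} also shows that $y_i$ is within a factor $\e^{\vep_r}$ of the value of the recursion from depth $r$ with constant boundary fields. By \eqref{identities} and \eqref{F-bounds}, the term of $v$ in \eqref{finite-bethe} lies between $0$ and $C\sum_{uv}\log(2d_ud_v)$, where the sum is over the edges at $v$. So (P1) provides uniform integrability, and (P3) turns \eqref{finite-bethe} into $n^{-1}\log Z_n(\beta,h)\convp\Phi(\beta,h)$.

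In the uncut graph, the Gibbs probability that $e$ is used is $w_eZ_{11}/(Z_{00}+w_eZ_{11})$. The same argument then gives $n^{-1}\langle X(S)\rangle_{\beta,h}\convp u(\beta,h)$. The left-hand side equals $-n^{-1}\partial_\beta\log Z_n$ and is monotone in $\beta$, and the limit is continuous. Hence the convergence is locally uniform in $\beta$. Integrating proves the last assertion. \qed

\subsection{Proof of Theorem \ref{thm-light}}\label{sec-light}

Let $\beta>\alpha$. By \eqref{F-bounds}, $\expec[Y]$ is finite and at most $h+\nu\expec[w]\expec[Y]$. Since $\nu\expec[w]<1$, we get $\expec[Y]\to0$ as $h\downarrow0$. By \eqref{identities} and \eqref{F-bounds}, $\log P_h(\bx)\le\sum_jx_j(h+\sum_{i<j}x_i)$. Hence
\[
\Phi(\beta,h)\le\mu h\expec[Y]+\expec[D^2]\expec[Y]^2\to0.
\]

Next suppose that $\Phi(\beta_0)=0$ for some $\beta_0<\alpha$, and fix $\beta\in(\beta_0,\alpha)$. By convexity, $u(\beta,h)\le\Phi(\beta_0,h)/(\beta-\beta_0)\to0$. As $X>0$, it follows that $Y\convp0$ as $h\downarrow0$. Choose $\Delta'$ such that $\nu'=\expec[(D^\star-1)\indic{D^\star\le\Delta'}]$ satisfies $\nu'\expec[w]>1$.

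Let $m\le\Delta'$ and $0<\vep\le1/\Delta'$, and let $\mathcal B_j$ be the event that $x_i\le\vep$ for all $i\ne j$. On $\mathcal B_j$ we have $F_h(\bx^{-j})\le h+\Delta'\vep$. Also $\sum_j\min\{x_j,1\}\mathbf 1_{\mathcal B_j}\le1$. So \eqref{identities} yields
\[
\min\{F_h(\bx),1\}\ge\frac{1}{1+h+\Delta'\vep}\sum_{j=1}^m\min\{x_j,1\}\mathbf 1_{\mathcal B_j}.
\]
Substitute $x_j=w_jY_j$, use $\min\{wY,1\}\ge w\min\{Y,1\}$, and take expectations in \eqref{rde}. Dividing by $\expec[\min\{Y,1\}]>0$ gives
\[
1\ge\frac{\nu'\expec[w]\,\prob(Y\le\vep)^{\Delta'}}{1+h+\Delta'\vep}.
\]
This is false for small $\vep$ and then small $h$. Hence $\Phi(\beta_0)>0$.

Since $\Phi$ is non-negative and non-increasing, \eqref{s-def} now gives $\min\{\Phi(\beta_0),\beta_0x\}\le s(x)\le\alpha x$ for every $\beta_0\in(0,\alpha)$. Thus $s>0$, and $s(x)/x\to\alpha$ as $x\downarrow0$. \qed

\section{Closing and cutting trails: proof of Propositions \ref{prop-entropy} and \ref{prop-blocks}}

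The \emph{volume} of a set of vertices is its total degree.

\subsection{Proof of Proposition \ref{prop-entropy}}

\begin{Lemma}[Removing ends]\label{lem-repair}
For every $\vep>0$ there is a $\delta>0$ such that the following holds with probability at least $1-\vep$, for large $n$. There is a map $S\mapsto S^\circ$ from systems with $\partial(S)\le\delta n$ to almost closed systems that is at most $\e^{\vep n}$-to-one and satisfies $X(S^\circ)\le X(S)+\vep n$.
\end{Lemma}

\begin{proof}
Call $v$ \emph{$r$-thin} if some vertex is at distance exactly $r$ from $v$, and the ball of radius $r$ around $v$ has volume less than $r^2$. We first show that this has probability at most $C\e^{-ar}$ for $r\le2\log n$.

Explore breadth first from $v$, stopping when the volume found reaches $r^2$. Let $A_j$ be the number of active half-edges after $j$ pairings. By (P2), outside an event of probability $C\e^{-ar}$, we have $A_j\ge aj$ for all $j\ge r/2$ until the exploration stops. Let $j_t$ be the number of pairings needed to pair all half-edges at distance less than $t$ from $v$. If $v$ is $r$-thin, then $j_t\ge t$ for $t\le r$, $j_{t+1}\ge j_t+A_{j_t}/2$ for $t<r$, and $j_r\le r^2$. Outside the exceptional event, the first two facts give $j_r\ge(1+a/2)^{r/2-1}$. For large $r$, this contradicts the third.

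By Markov's inequality, if $r_0$ is a large power of $2$, then with probability at least $1-\vep/2$ there are at most $n/r^2$ $r$-thin vertices for every power of two $r\in[r_0,2\log n]$. We work on this event.

Given $S$, let $T$ be the set of vertices with an odd number of used half-edges. Each of them carries an end, so $|T|\le\delta n$. Every component of the graph contains an even number of them. For $r=r_0,2r_0,\ldots$ up to $2\log n$, pair off remaining vertices of $T$ at distance at most $2r$ for as long as possible, joining each pair by a shortest path.

After round $r$, the remaining vertices have disjoint balls of radius $r$. By parity, each shares its component with another remaining vertex. Hence each is $r$-thin or has a ball of volume at least $r^2$, and at most $Cn/r^2$ remain. After the last round, fewer than $n/\log n$ remain. The total length of the joining paths is at most
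\[
r_0\delta n+\sum_r2r\cdot\frac{Cn}{r^2}\le\Big(r_0\delta+\frac{4C}{r_0}\Big)n .
\]

Let the used edges of $S^\circ$ be the symmetric difference of those of $S$ with all the joining paths. Keep the local state at each vertex that has no end and meets no joining path. At every other vertex, choose a maximal matching of the used half-edges. Then the ends of $S^\circ$ are exactly one at each remaining vertex of $T$, so $S^\circ$ is almost closed. If we take $r_0$ large and then $\delta$ small, an arbitrarily small proportion of the vertices and edges is changed. The two bounds follow from (P1).
\end{proof}

For the upper bound in Proposition \ref{prop-entropy}, note that $N_n(x)\le h^{-n/\log n}\e^{\beta xn}Z_n(\beta,h)$, and optimize over $\beta$ and $h$.

For the lower bound, fix $\vep>0$, take $\delta$ from Lemma \ref{lem-repair}, and put $h=\e^{-(C_0+1)/\delta}$. Let $\beta$ minimize $\Phi(\beta,h)+\beta x$ over $[0,\infty)$. Then $\beta\le C_0/x$ and $u(\beta,h)\le x$, with equality in the latter if $\beta>0$. Whp the Gibbs measure has the following three properties.
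\begin{itemize}
\item The event $\partial(S)>\delta n$ has probability at most $\e^{C_0n}h^{\delta n}=\e^{-n}$, because $Z_n\ge1$.
\item The event $X(S)\le(x+\vep)n$ has probability bounded away from $0$, by Markov's inequality.
\item If $\beta>0$, the event $X(S)<(x-\vep)n$ has probability at most $\e^{t(x-\vep)n}Z_n(\beta+t,h)/Z_n(\beta,h)$. For small $t>0$ this is exponentially small, since $\partial_\beta\Phi(\beta,h)=-x$.
\end{itemize}
So the systems with $\partial(S)\le\delta n$, $X(S)\le(x+\vep)n$ and $\beta X(S)\ge\beta(x-\vep)n$ carry a positive proportion of $Z_n(\beta,h)$. Each contributes at most $\e^{-\beta(x-\vep)n}$. Their number is therefore at least
\[
a\,Z_n(\beta,h)\,\e^{\beta(x-\vep)n}\ge\exp\big\{n\big(s(x)-C_0\vep/x-\op(1)\big)\big\}.
\]
By Lemma \ref{lem-repair}, we get $n^{-1}\log N_n(x+2\vep)\ge s(x)-C_0\vep/x-2\vep$ with probability at least $1-2\vep$, for large $n$. Since $N_n$ is monotone and $s$ is continuous, the proposition follows. \qed

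\subsection{Proof of Proposition \ref{prop-blocks}}

\begin{Lemma}[A regular subtree]\label{lem-tree}
Let $\mathcal F$ be a non-empty set of vectors of length $m$, in which each coordinate takes at most $V$ values. There are integers $\kappa_i\in[0,\log V]$ and a random $g\in\mathcal F$ such that $\prob(g(i)=j\mid g(1),\ldots,g(i-1))\le\e^{-\kappa_i}$ for all $i$ and $j$, and
\[
\sum_{i=1}^m\kappa_i\ge\log|\mathcal F|-m\big(1+\log(1+\log V)\big).
\]
\end{Lemma}

\begin{proof}
View $\mathcal F$ as the set of leaves of its tree of prefixes. For $i=m,m-1,\ldots,1$, classify the nodes at depth $i-1$ by the integer part of the logarithm of their number of children. Keep the class that carries most leaves, and call its value $\kappa_i$. Delete the other nodes at this depth, together with their descendants and any ancestors that lose all their leaves. This does not change the number of children of a surviving deeper node.

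At least $|\mathcal F|(1+\log V)^{-m}$ leaves survive, and every surviving node at depth $i-1$ has between $\e^{\kappa_i}$ and $\e^{\kappa_i+1}$ children. Let $g$ be the result of descending from the root through uniformly chosen children.
\end{proof}

Put $M_1=\lceil(\log n)^{0.92}\rceil$ and $V=\exp\{(\log n)^{0.95}\}$. Call a vertex \emph{regular} if its ball of radius $M_1$ induces a tree and has volume at most $V$. Explore breadth first from a uniform vertex, stopping when the volume exceeds $V$. Each pairing activates at most $2\nu$ half-edges in expectation, and hits an active half-edge with probability $O(V/n)$. So a uniform vertex is irregular with probability at most $C(2\nu)^{M_1+1}/V+CV^2/n$. Whp there are thus at most $n/(\log n)^3$ irregular vertices. By the Cauchy--Schwarz inequality, their volume is then $o(n/M)$. The rest of the proof is deterministic.

\paragraph{Blocks.}
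Let $S\in\mathcal S$. Orient its trails, and cut each into consecutive pieces of $M$ edges and a leftover of fewer than $M$ edges. A piece that starts at a regular vertex is a \emph{block}. A block is a path, and it is determined by its first and last edges.

Only $o(n)$ used edges lie outside the blocks. Indeed, pieces starting at irregular vertices account for $M\cdot o(n/M)$ edges, and leftovers of open trails for at most $Mn/\log n$. Leftovers of closed trails longer than $M_1$ account for at most $M\ell_n/M_1$ edges. Shorter closed trails visit only irregular vertices.

The first $M'$ edges of a block form its \emph{entry window}, and the last $M'$ edges its \emph{exit window}. The \emph{record} of $S$ consists of the sets of entry and exit windows, as directed paths, together with the local states of $S$ at all vertices that meet a window or a used edge outside the blocks. There are at most $\ell_n/M$ blocks and $M'=o(M)$, so a record involves $o(n)$ vertices. By (P1), there are $\e^{o(n)}$ records. Hence at least $\e^{(s_1-o(1))n}$ members of $\mathcal S$ share one record. Denote its windows by $\In_1,\ldots,\In_m$ and $\Out_1,\ldots,\Out_m$.

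Each of these systems defines a permutation $g$ of $[m]$, where the block that begins with $\In_i$ ends with $\Out_{g(i)}$. Conversely, $g$ determines the blocks. The blocks determine the local states at all vertices not covered by the record, so $g$ determines $S$. We obtain a set $\mathcal F$ of at least $\e^{(s_1-o(1))n}$ permutations, each satisfying (a). Each coordinate takes at most $V$ values.

\paragraph{Stages.}
Apply Lemma \ref{lem-tree} to $\mathcal F$. As $m\le\ell_n/M$, we get $\sum_i\kappa_i\ge(s_1-o(1))n$. Sort the indices by decreasing $\kappa_i$, and let $I_1,\ldots,I_L$ be the consecutive groups of $k_1$ indices, where $L=\lfloor m/k_1\rfloor=O((\log n)^{0.1})$. Put $\lambda_t=\min_{i\in I_t}\kappa_i$. Every index in the group after $I_t$, including the last incomplete group, has $\kappa_i\le\lambda_t$. Therefore
\[
k_1\sum_{t=1}^L\lambda_t\ge\sum_{i=1}^m\kappa_i-k_1\log V\ge(s_1-o(1))n .
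\]
Since $s_1>c_1$, this gives $\sum_t\lambda_t\ge\log k_1$ for large $n$, which proves (b). \qed

\section{Wiring the stages: proof of Proposition \ref{prop-links}}

\subsection{Reduction to two independent wirings}

\begin{Lemma}[Planting]\label{lem-plant}
Let $A,A'$ be i.i.d.\ random subsets of a finite set, with law $\pi$. Let $\mathcal W$ contain each element independently with probability $p$, and put $\miss(\mathcal W)=\min\{|B\setminus\mathcal W|\colon\pi(B)>0\}$. Then
\[
\expec[\miss(\mathcal W)]\le\log\expec\big[(\e/p)^{|A\cap A'|}\big].
\]
\end{Lemma}

\begin{proof}
Take $A$ independent of $\mathcal W$, and put $\mathcal Y=A\cup\mathcal W$. The likelihood ratio of $\mathcal Y$ with respect to $\mathcal W$ is $\Lambda(y)=\sum_{B\subset y}\pi(B)p^{-|B|}$. So $\expec[\log\Lambda(\mathcal Y)]$ is a relative entropy, and hence non-negative. If $B\subset\mathcal Y$, then $B\setminus\mathcal W\subset A\cap B$. Thus
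\[
\e^{\miss(\mathcal W)}\Lambda(\mathcal Y)\le\sum_B\pi(B)\indic{B\subset\mathcal Y}\,p^{-|B|}\,\e^{|A\cap B|}.
\]
Since $\prob(B\subset\mathcal Y\mid A)=p^{|B\setminus A|}$, the right-hand side has expectation $\expec[(\e/p)^{|A\cap A'|}]$. Take logarithms and apply Jensen's inequality.
\end{proof}

We apply the lemma to $A=A(g,\tau)$, where the $\tau_t$ are uniform bijections, independent of each other and of $g$. Let $A'=A(g',\tau')$ be an independent copy. Define
\[
\varphi=g^{-1}\circ g',\qquad\psi_t=\tau_t^{-1}\circ\varphi\circ\tau_t .
\]
Then $\varphi$ is a permutation of the entries. The map $\psi_t$ is a partial injection of $[k]$, defined at those $r$ for which $\varphi(\tau_t(r))\in I_t$. Let
\[
\mathcal C=\{r\in[k]\colon\psi_L\circ\cdots\circ\psi_1(r)\text{ is defined and equals }r\}.
\]
Thus $r\in\mathcal C$ precisely when the links of $A$, combined with the blocks of $g'$, lead from $\mathsf u_r$ through $I_1,\ldots,I_L$ to $\mathsf v_r$. In that case, let $C_r\subset A$ be the set of the $L+1$ links used. These sets are disjoint. The next lemma is the place where the entropy condition \eqref{dispersed} enters.

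\begin{Lemma}[Few demands survive a change of blocks]\label{lem-collide}
For every $Q\subset[k]$,
\[
\prob(Q\subset\mathcal C)\le\big((8\e)^L/k\big)^{|Q|}.
\]
\end{Lemma}

We prove this lemma in Section \ref{sec-collide}. We repeatedly use the inequality $(N)_j\ge(N/\e)^j$ for $0\le j\le N$.

\paragraph{Completion of the proof of Proposition \ref{prop-links}.}
Condition on $g,\tau,g'$, and let $T\subset A$. Put $f(T)=\#\{r\in\mathcal C\colon C_r\subset T\}$. We claim that
\begin{equation}\label{T-bound}
\prob(T\subset A'\mid g,\tau,g')\le(\e/k)^{|T|-f(T)}.
\end{equation}
We may assume that this probability is positive. The links of $T$, together with the blocks $i\mapsto g'(i)$ that they touch, then form disjoint chains through consecutive stages. Exactly $f(T)$ chains contain both a source and a destination.

Give the entry $\tau'_t(r)$ the label $r$. The event $T\subset A'$ requires all entries of a chain to have the same label, which is fixed in advance if the chain contains a source or a destination. Reveal $\tau'_1,\ldots,\tau'_L$ in this order. Every entry of a chain has a prescribed label when its stage is revealed, except for the first entry of a chain with neither a source nor a destination. So each chain prescribes as many labels as it has links, or one fewer if it contains both a source and a destination. A uniform bijection takes $j$ prescribed values with probability at most $1/(k)_j\le(\e/k)^j$. This proves \eqref{T-bound}.

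Put $\eta=\e^2/(kp)$, so that $8\e\eta\le1$. By \eqref{T-bound},
\begin{align*}
\expec\big[(\e/p)^{|A\cap A'|}\mid g,\tau,g'\big]
&\le\sum_{T\subset A}(\e/p)^{|T|}\,\prob(T\subset A'\mid g,\tau,g')\le\sum_{T\subset A}\eta^{|T|}k^{f(T)}\\
&\le(1+\eta)^{k(L+1)}\sum_{Q\subset\mathcal C}\big(k\eta^{L+1}\big)^{|Q|}.
\end{align*}
In the last step we split $T$ into the sets $C_r$ that it contains and the remaining links. By Lemma \ref{lem-collide}, the final sum has expectation at most $(1+\eta(8\e\eta)^L)^k\le\e^{k\eta}$. Hence
\[
\log\expec\big[(\e/p)^{|A\cap A'|}\big]\le(L+2)k\eta=\e^2(L+2)/p,
\]
and Lemma \ref{lem-plant} completes the proof. \qed

\subsection{Proof of Lemma \ref{lem-collide}}\label{sec-collide}

\paragraph{The permutation $\varphi$ has few cycles.}
Let $\xi_t$ be the number of cycles of $\varphi$ that are contained in $I_t$, counting fixed points as cycles. Given $g$ and $g'(1),\ldots,g'(i-1)$, at most one value of $g'(i)$ makes $i$ the largest element of its cycle. Indeed, following $\varphi$ backwards from $i$ through smaller indices leads to the first point of a path, and $\varphi(i)$ must be that point. For $i\in I_t$, this value has conditional probability at most $\e^{-\lambda_t}$, by \eqref{dispersed}. Representing cycles by their largest elements and conditioning successively, we obtain for all integers $c_1,\ldots,c_L\ge0$ that
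\begin{equation}\label{cycles}
\expec\Big[\prod_{t=1}^L(\xi_t)_{c_t}\Big]\le\prod_{t=1}^L\big(k\e^{-\lambda_t}\big)^{c_t}.
\end{equation}

\paragraph{The probability of prescribed arcs.}
Let $\Gamma$ be a partial injection of $[k]$ with $q$ arcs. Suppose that it consists of $b$ paths, each with at least one arc, and of $c$ cycles with lengths $l_1,\ldots,l_c$. It involves $q+b\le k$ points, and $b\le k/2$. The restriction of $\tau_t$ to these points is a uniform injection into $I_t$.

If $\Gamma\subset\psi_t$, then $\tau_t$ maps the cycles of $\Gamma$ onto distinct cycles of $\varphi$ in $I_t$. This can be done in at most $(\xi_t)_c\,l_1\cdots l_c\le(\xi_t)_c\,2^q$ ways. The image of a path is determined by the image of its first point, which leaves at most $(k)_b$ choices for the paths. Hence
\[
\prob(\Gamma\subset\psi_t\mid g,g')\le(\xi_t)_c\,2^q\,\frac{(k)_b}{(k)_{q+b}}=\frac{(\xi_t)_c\,2^q}{(k-b)_q}\le(\xi_t)_c\Big(\frac{4\e}{k}\Big)^q .
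\]
The $\tau_t$ are independent. So if each $\Gamma_t$ has $q$ arcs and $c_t$ cycles, then \eqref{cycles} gives
\begin{equation}\label{arcs}
\prob(\Gamma_t\subset\psi_t\text{ for all }t)\le(4\e)^{qL}\prod_{t=1}^Lk^{-(q-c_t)}\,\e^{-\lambda_tc_t}.
\end{equation}

\paragraph{Summing over trajectories.}
Let $q=|Q|$. If $Q\subset\mathcal C$, then every $r\in Q$ has a trajectory $r=r_0,r_1,\ldots,r_L=r$ with $r_t=\psi_t(r_{t-1})$. For each $t$, the $q$ arcs $(r_{t-1},r_t)$ form a partial injection $\Gamma_t\subset\psi_t$. We sum \eqref{arcs} over all such families, adding the trajectories one at a time.

Call an arc \emph{closing} if its addition completes a cycle of $\Gamma_t$. Apart from the factor $(4\e)^{qL}$, the bound \eqref{arcs} assigns weight $\e^{-\lambda_t}$ to a closing arc in stage $t$, and weight $1/k$ to every other arc. A closing arc goes from the last point of a maximal, possibly trivial, path of the earlier arcs to its first point. Given the earlier trajectories, each of its two endpoints therefore determines the other.

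Fix the earlier trajectories, and fix the set $J\subset[L]$ of stages in which the new trajectory has a non-closing arc. If $J=\varnothing$, there is at most one such trajectory, and its weight is $\e^{-\sum_t\lambda_t}\le1/k$. If $J\ne\varnothing$, the head of the last non-closing arc is determined by tracing the closing arcs back from $r_L=r$. So there are at most $k^{|J|-1}$ such trajectories, each of weight at most $k^{-|J|}$.

In both cases the total weight is at most $1/k$. Summing over $J$, each new trajectory contributes a factor of at most $2^L/k$. Hence $\prob(Q\subset\mathcal C)\le(4\e)^{qL}(2^L/k)^q$. \qed

\section{Hiding links in the graph: proof of Proposition \ref{prop-hidden}}

We build $G$ as in (P2). A \emph{port} is a pair of unpaired half-edges at one vertex that we set aside. We never select these half-edges, but one of them may later be drawn as a partner, in which case the port is \emph{destroyed}. Steps 1 and 2 make $O(kK+\ell)=o(n)$ pairings in total, so (P2) applies throughout. Note that $\nu>1$ implies $\prob(D\ge3)>0$.

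\paragraph{Step 1: access graphs.}
Fix $\vep\in(0,\zeta/2)$ with $(\zeta-2\vep)^2c_0>c_1$. Treat the $2k$ terminals in turn, revealing each only when its turn comes. It is then fresh with probability $1-o(1)$. If it is fresh, explore from it for $C_1K$ pairings, or until no active half-edge is left. By (P2), with conditional probability at least $\zeta-\vep-o(1)$, at least $aC_1K$ half-edges are active at the end, where $a$ does not depend on the integer $C_1$.

In that case, pair $\lfloor aC_1K/2\rfloor$ further active half-edges, without activating new ones. Create a port at each fresh vertex of degree at least $3$ that is found in this way, up to a maximum of $2K$ ports. If $C_1$ is large, we obtain $2K$ ports with probability $1-o(1)$, and we then call the terminal \emph{equipped}. The edges paired during its turn form its access graph.

Each terminal is equipped with conditional probability at least $\zeta-2\vep$. So, for some $a'>0$, whp at least $(1+a')k_1$ demands have both terminals equipped.

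\paragraph{Step 2: connecting edges.}
Repeat the following $C_2\ell$ times. Select a half-edge at a fresh vertex of degree at least $3$, and pair it. If the partner belongs to another fresh vertex of degree at least $3$, create a port at each of the two endpoints, and orient the edge away from the first. The conditional success probability is bounded away from zero. For large $C_2$, we whp obtain at least $2\ell$ connecting edges.

Each later pairing destroys a given port with probability $O(1/n)$. So each port from Steps 1 and 2 is destroyed with probability $o(1)$.

\paragraph{Step 3: the remaining pairing.}
Let $\{p_1,p_1'\},\ldots,\{p_J,p_J'\}$ be the intact ports, where $J=o(n)$. Let $\mathsf H'$ be the set of all other unpaired half-edges, and write $|\mathsf H'|=2m'$, so that $m'\ge an$. Pair $\mathsf H'$ uniformly, and call the resulting multigraph $G'$.

Now insert the ports one at a time. For the $j$th port, choose uniformly, and independently of everything else, among the following $2m'+2j-1$ options. Either pair $p_j$ with $p_j'$, or pick one of the $2m'+2j-2$ half-edges already present, say $y$ with current partner $y'$, and replace the pair $yy'$ by the pairs $yp_j$ and $p_j'y'$. Every pairing of the enlarged set arises from exactly one previous pairing and one option. By induction, the final pairing is uniform, so the graph $G$ has the law of $\CM$.

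Each edge $e$ of $G'$ has been turned into a trail $T_e$ of $G$, which passes through the vertices of the ports inserted into it. These trails are edge-disjoint, and they avoid the edges paired in Steps 1 and 2. Give the edges of $G$ i.i.d.\ weights, and let $e$ inherit the weight of the first edge of $T_e$, in some fixed orientation. Only $o(n)$ edges of $G$ are not used in this way, so their total weight is $\op(n)$. This proves (a) and (b).

Call the $j$th port \emph{useful} if its option is a half-edge $y\in\mathsf H'$. This has probability at least $1-J/m'=1-o(1)$. The location of a useful port is the edge $e$ of $G'$ that contains $y$, and its vertex lies on $T_e$. Given Steps 1 and 2, the weighted graph $G'$ and the set of useful ports, the locations are independent and uniform.

By Markov's inequality, only $\op(kK)$ ports from Step 1 and $\op(\ell)$ ports from Step 2 are destroyed or fail to be useful. So all but $\op(k)$ equipped terminals retain at least $K$ useful ports, and whp at least $\ell$ connecting edges retain both of theirs. Select $k_1$ demands, their marked vertices and $\ell$ connecting edges among these, without looking at the locations. This proves (c) and (d). \qed

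\section{Extensions to other random graphs}\label{sec-ext}

\paragraph{Proof of Theorem \ref{thm-ext}.}
Conditioned on being simple, $\CM$ is a uniform simple graph with degrees $\boldsymbol d$. Under Condition \ref{cond}, the probability that it is simple is bounded away from zero \cite{Jan}. Convergence in probability to a constant is therefore preserved by the conditioning. For random degrees, pass to a subsequence along which Condition \ref{cond} holds a.s., and condition on the degrees. \qed

\paragraph{Proof of \eqref{regular} and \eqref{values}.}
Let $D=d$ and $w=\e^{-\beta}$. For $y>0$, let $F(y)$ be $F_h$ evaluated at $d-1$ copies of $wy$, and let
\[
f(y)=\log\expec\big[(1+\phi wy)^d\big]-\frac d2\log(1+wy^2).
\]
By \eqref{F-bounds}, $F(y)-y$ is positive for small $y$ and negative for large $y$. Its zeros are constant solutions of \eqref{rde}, so it has exactly one zero $y^\star$, and $\Phi(\beta,h)=f(y^\star)$. By \eqref{identities},
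\[
f'(y)=\frac{dw\,(F(y)-y)}{(1+wyF(y))(1+wy^2)},
\]
so $y^\star$ maximizes $f$. Substituting $\sqrt w\,y=\tan\theta$ gives
\[
\Phi(\beta,h)=\log\max_{0\le\theta\le\pi/2}\expec\big[(\cos\theta+\sqrt w\,\phi\sin\theta)^d\big].
\]
Letting $h\downarrow0$ proves \eqref{regular}.

Now take $\beta=0$. For $d=3$, the expectation in \eqref{regular} equals $3\cos\theta-2\cos^3\theta$, with maximum $\sqrt2$. For even $d$, let $N'$ be an independent copy of $N$. All even moments of $N'$ are at least $1$, so expanding the power gives
\[
\expec\big[(\cos\theta+N\sin\theta)^d\big]\le\expec\big[(N'\cos\theta+N\sin\theta)^d\big]=(d-1)!!,
\]
with equality at $\theta=\pi/2$. \qed

\begin{thebibliography}{99}\small
\bibitem{AS} L. Addario-Berry and S. Sen. Geometry of the minimal spanning tree of a random 3-regular graph. arXiv:1810.03802.
\bibitem{Ald} D. Aldous. Cost-volume relationship for flows through a disordered network. \emph{Math. Oper. Res.} 33 (2008).
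\bibitem{AB} D. Aldous and S. Bhamidi. Edge flows in the complete random-lengths network. \emph{Random Structures Algorithms} 37 (2010).
\bibitem{AC} N. Alon and M. Capalbo. Finding disjoint paths in expanders deterministically and online. \emph{Proc. FOCS} (2007).
\bibitem{Alt} F. Altarelli, A. Braunstein, L. Dall'Asta, C. De Bacco and S. Franz. The edge-disjoint path problem on random graphs by message-passing. \emph{PLoS ONE} 10 (2015).
\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.} 194 (2021).
\bibitem{BGKNT} M. Bayati, D. Gamarnik, D. Katz, C. Nair and P. Tetali. Simple deterministic approximation algorithms for counting matchings. \emph{Proc. STOC} (2007).
\bibitem{BHH} S. Bhamidi, R. van der Hofstad and G. Hooghiemstra. Universality for first passage percolation on sparse random graphs. \emph{Ann. Probab.} 45 (2017).
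\bibitem{BS} S. Bhamidi and S. Sen. Geometry of the minimal spanning tree in the heavy-tailed regime: new universality classes. arXiv:2009.10696.
\bibitem{BLS} C. Bordenave, M. Lelarge and J. Salez. Matchings on infinite graphs. \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{Bou} J. Bourgain. The discretized sum-product and projection theorems. \emph{J. Anal. Math.} 112 (2010).
\bibitem{BFSU} A. Broder, A. Frieze, S. Suen and E. Upfal. Optimal construction of edge-disjoint paths in random graphs. \emph{SIAM J. Comput.} 28 (1998).
\bibitem{DSS} F. Daly, M. Schulte and S. Shneer. First passage percolation on Erd\H{o}s--R\'enyi graphs with general weights. arXiv:2308.12149.
\bibitem{DFSY} C. De Bacco, S. Franz, D. Saad and C. H. Yeung. Shortest node-disjoint paths on random graphs. \emph{J. Stat. Mech.} (2014).
\bibitem{DK} P. S. Dey and D. Kim. Mean-field fluctuations for first-passage percolation with symmetric kernels. arXiv:2611.17234.
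\bibitem{DKN} N. Dragani\'c, M. Krivelevich and R. Nenadov. Rolling backwards can move you forward: on embedding problems in sparse expanders. \emph{Trans. Amer. Math. Soc.} 375 (2022).
\bibitem{Fis} M. E. Fisher. On the dimer solution of planar Ising models. \emph{J. Math. Phys.} 7 (1966).
\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park. Thresholds versus fractional expectation-thresholds. \emph{Ann. of Math.} 194 (2021).
\bibitem{Fri} A. Frieze. Edge-disjoint paths in expander graphs. \emph{SIAM J. Comput.} 30 (2001).
\bibitem{FZ} A. Frieze and L. Zhao. Optimal construction of edge-disjoint paths in random regular graphs. \emph{Combin. Probab. Comput.} 9 (2000).
\bibitem{HL} O. J. Heilmann and E. H. Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.} 25 (1972).
\bibitem{vdH1} R. van der Hofstad. \emph{Random Graphs and Complex Networks, Volume 1}. Cambridge University Press (2017).
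\bibitem{vdH2} R. van der Hofstad. \emph{Random Graphs and Complex Networks, Volume 2}. Cambridge University Press (2024).
\bibitem{Jan} S. Janson. The probability that a random multigraph is simple. \emph{Combin. Probab. Comput.} 18 (2009).
\bibitem{MM} E. Marinari and R. Monasson. Circuits in random graphs: from local trees to global loops. \emph{J. Stat. Mech.} (2004).
\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik. A second moment proof of the spread lemma. Preprint (2022).
\bibitem{PU} D. Peleg and E. Upfal. Constructing disjoint paths on expander graphs. \emph{Combinatorica} 9 (1989).
\bibitem{Sha} C. E. Shannon. Memory requirements in a telephone exchange. \emph{Bell System Tech. J.} 29 (1950).
\end{thebibliography}

\end{document}
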